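\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Prob}{\operatorname{Prob}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}{\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}

\begin{document}

\title[Motives with the Hodge numbers of a hypersurface]{A critical dimension for motives over $\Z$ with the Hodge numbers of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
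Chenevier asked for which $(n,d)$ there is a motive over $\Q$ with everywhere good reduction and the Hodge numbers of a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}$, and whether it can then be chosen with rational coefficients. We treat odd $n\ge661$; smaller odd $n$ are excluded by the Hasse--Weil conjectures. We prove that there is an integer $n^*\le1635$ such that, apart from finitely many pairs $(n,d)$, the motive exists if and only if $n\ge n^*$, and can then be chosen with rational coefficients. We also show that the corresponding problem for sums of regular automorphic representations has a threshold of width at most $3$ in $n(d-2)/d$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin}, every curve of positive genus over $\Q$ has a prime of bad reduction. In particular, no plane curve of degree at least $3$ is smooth over $\Z$. It is not known whether a hypersurface of degree $d$ in $\mathbb P^{n-1}$, with $n,d\ge3$, can be smooth over $\Z$. Its middle cohomology would be a motive with everywhere good reduction, and the Hodge numbers of such motives are constrained by explicit formulas, see \cite{Mestre,CL}. In this way Chenevier \cite[Theorem A]{Ch} proved, assuming the Hasse--Weil conjectures, that one must have $n(d-2)/d>661.168$ when $n$ is odd.

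In order to decide whether this obstruction reflects an actual threshold for existence, he posed the following questions, \cite[Questions C and D]{Ch}. We state them for odd $n$.
\begin{itemize}
\item[(C)] Is there an effective motive $M$ over $\Q$, pure of weight $n-2$, with coefficients in $\overline\Q$ and everywhere good reduction, which has the middle Hodge numbers of a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}$?
\item[(D)] If so, can $M$ be chosen with coefficients in $\Q$, and with a nondegenerate alternating pairing $M\otimes M\to\Q(2-n)$?
\end{itemize}
The closest earlier results are in \cite[Theorem B]{Ch}, and they are stated for automorphic representations. There the analogue of (C) is answered positively for all $d$ when $n\ge11139$, for $d=3$ when $n\ge4893$, and for the pair $(2773,3)$. The analogue of (D) is answered positively for infinitely many $d$ when $n\ge11139$.

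In this article we show that there is a threshold, and that it is the same for both questions. More precisely, there is an odd integer $n^*\le1635$ such that, for all but finitely many pairs $(n,d)$ with $n\ge661$ odd, the motive in (C) does not exist if $n<n^*$, whereas the motive in (D) exists if $n\ge n^*$, see Theorem \ref{thm:main}. This is unconditional, with motives taken in the sense of absolute Hodge cycles. In the automorphic setting we prove that existence for one pair $(n,d)$ implies existence for every pair for which $n(d-2)/d$ is larger by at least $3$, see Theorem \ref{thm:regular}. Consequently the analogue of (C) has a positive answer whenever $n$ is odd and $n(d-2)/d\ge928$. We do not determine $n^*$, and we do not treat even $n$.

Our approach avoids constructing the motives near the threshold. The Hodge vectors of motives with everywhere good reduction span a convex cone, whose shape is unknown. When $n$ or $d$ increases, the suitably rescaled Hodge vector of a hypersurface moves in a direction close to $(w^2e^{-w^2/2v})_w$, where $v=n(d-2)/3d$. We show that this direction is interior to the cone, using only elliptic modular forms and five Siegel modular forms. Hence a Hodge vector which has reached the cone moves into its interior. There, all large integral vectors come from motives with rational coefficients. The interpretation of Hodge numbers by a random walk, and the use of Siegel modular forms to supply the small weights, are taken from \cite{Ch}.

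\section{Preliminaries on motives and modular forms}
\label{sec:prelim}

Throughout, $n,d\ge3$ are integers, $n$ is odd, and $c(n,d)=n(d-2)/d$. For odd $N$ we set $I_N=\{1,3,\dots,N\}$. We write $e_w$, $w\in I_N$, for the standard basis of $\R^{I_N}$, and we view $\R^{I_N}$ as a subspace of $\R^{I_{N+2}}$.

By a {\em motive} we mean a pure motive over $\Q$ for absolute Hodge cycles, \cite[\S6]{DM}, with rational coefficients unless otherwise stated. It is {\em effective of weight $N$} if it is a direct summand of $h^N(X)$ for a smooth projective $X/\Q$. We call it {\em good} if for every prime $\ell$ its $\ell$-adic realization is unramified outside $\ell$ and crystalline at $\ell$. Both properties pass to direct sums, tensor products and direct summands. These motives are polarizable, so a motive of odd weight always carries a pairing as in (D).

The {\em Hodge vector} of an effective motive of odd weight $N$ is the element of $\Z^{I_N}$ whose coordinate at $w$ is the Hodge number $h^{p,q}$ with $p-q=w$. Let $\Sigma_N$ be the semigroup of Hodge vectors of good effective motives of weight $N$, and let $\cC_N\subset\R^{I_N}$ be the convex cone that it spans. Tensoring with $\Q(-1)$ shows that $\Sigma_N\subset\Sigma_{N+2}$.

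We write $h_{n,d}\in\Z^{I_{n-2}}$ for the Hodge vector of the middle cohomology of a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}$. By the formula of Griffiths, see \cite[\S2]{Ch},
\begin{equation}\label{eq:griffiths}
h_{n,d}(w)=\#\{(k_1,\dots,k_n)\in\{1,\dots,d-1\}^n:\ k_1+\dots+k_n=(n+w)d/2\}.
\end{equation}
The motive in (D) exists if and only if $h_{n,d}\in\Sigma_{n-2}$. A motive as in (C) has coefficients in some number field $E$, and forgetting the action of $E$ multiplies its Hodge vector by $[E:\Q]$. So its existence implies that $h_{n,d}\in\cC_{n-2}$.

A {\em regular form of degree $m$} is a regular algebraic, self-dual symplectic, cuspidal automorphic representation of $\GL_{2m}$ over $\Q$ of level one. Its weights are the numbers $\pm w/2$, where $w$ runs through a set $W$ of $m$ odd positive integers. We call $W$ its {\em weight set}.

Put $m_w=\dim S_{w+1}(\SL_2(\Z))$. There is a regular form with weight set $\{w\}$ exactly when $m_w>0$, that is, when $w$ does not belong to
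\[\cE=\{1,3,5,7,9,13\}.\]
One has $m_w\le w$, and $m_w=1$ for $w=11,15,17,19,21,25$.

The regular forms of degree $2$ correspond to the Siegel eigenforms in $S_{j,k}(\Sp_4(\Z))$, $k\ge3$, which are not Saito--Kurokawa lifts. The weight set is $\{j+2k-3,j+1\}$, see \cite{CL,CR}. We will use the following examples.
\begin{equation}\label{eq:table}
{\small\begin{array}{|c|c|c|c|c|c|c|c|}\hline
(j,k)&(0,20)&(2,14)&(4,12)&(6,8)&(8,9)&(12,6)&(12,10)\\\hline
W&\{37,1\}&\{27,3\}&\{25,5\}&\{19,7\}&\{23,9\}&\{21,13\}&\{29,13\}\\\hline
\end{array}}
\end{equation}
The first space contains an eigenform which is not a lift, and the next five have dimension one, see \cite{CR,vdG}. The last one is nonzero since it contains $E_4\cdot S_{12,6}$, where $E_4$ is the Eisenstein series of weight $4$.

The following theorem summarizes the known results on motives that we need.

\begin{Theorem}\label{thm:motives}
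\begin{itemize}
\item[(1)] {\rm(\cite{Scholl})} For every odd $w\ge1$ there is a good effective motive $M_w$ of weight $w$ with Hodge vector $m_we_w$.
\item[(2)] {\rm(\cite{FC,Petersen,Weissauer})} If $\{w,s\}$, $w>s$, is the weight set of a regular form, then a positive multiple of $e_w+e_s$ lies in $\Sigma_w$. If the corresponding space $S_{j,k}$ has dimension one, then $e_w+e_s\in\Sigma_w$.
\end{itemize}
\end{Theorem}

The motive in (2) is the Hecke isotypic part of the interior cohomology $H^3_!(\mathcal A_2,\mathbb V_{j+k-3,k-3})$, which has rank $4$ over the Hecke field. It is a subrealization of pure weight $w$ of $H^w$ of a smooth Kuga--Sato variety. Hence it is an effective motive in our sense, see \cite[\S4]{Jannsen}. For its Hodge types and good reduction, see \cite[Chapter VI]{FC}.

\section{The semigroup of Hodge vectors}

In this section $N\ge249$ is odd. We first exhibit interior points of $\cC_N$.

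\begin{Lemma}\label{lem:interior}
Let $x\in\R^{I_N}$ have positive coordinates. Then $x$ is interior to $\cC_N$ if one of the following conditions holds:
\begin{itemize}
\item[a)] $x_{43}>x_1$, \ $x_{21}>x_1+x_{13}$, \ $x_{27}>x_3$, \ $x_{25}>x_5$, \ $x_{19}>x_7$ \ and \ $x_{23}>x_9$;
\item[b)] $\max_w x_w<\frac32\min_w x_w$.
\end{itemize}
\end{Lemma}
\begin{Proof}
Both conditions are open, so it is enough to show that $x\in\cC_N$. Since $e_w\in\cC_N$ for $w\notin\cE$, it suffices to remove the coordinates in $\cE$ by subtracting elements of $\cC_N$, while keeping the other coordinates nonnegative.

The motive $\Sym^2M_{11}\otimes M_{21}$ has Hodge vector $e_{43}+e_{21}+e_1$. In case a) we use this vector and the five middle columns of \eqref{eq:table}.

For $s\in\cE$ and $a\in\{11,15,25\}$, the Hodge vector of $\Sym^2M_a\otimes M_{2a+s}$ is a positive multiple of $e_{4a+s}+e_{2a+s}+e_s$. In case b) we subtract $x_s/3$ times the latter vector for every $s$ and $a$. For a given $a$, the twelve indices $2a+s$, $4a+s$ are distinct. For the three values of $a$ they lie respectively in
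\[[23,35]\cup[45,57],\qquad[31,43]\cup[61,73],\qquad[51,63]\cup[101,113].\]
So each index outside $\cE$ is used at most twice, and its coordinate stays positive.
\end{Proof}

\begin{Lemma}\label{lem:lattice}
The semigroup $\Sigma_N$ generates the group $\Z^{I_N}$.
\end{Lemma}
\begin{Proof}
For $k\ge0$ of either parity, let $\Lambda_k\subset\Z[t^{\pm1}]$ be the group generated by the polynomials $\sum h^{p,q}t^{p-q}$ of good effective motives of weight $k$. Then $1\in\Lambda_0$, $\Lambda_k\subset\Lambda_{k+2}$ and $\Lambda_k\Lambda_l\subset\Lambda_{k+l}$. We set $[w]=t^w+t^{-w}$, and we must show that $[w]\in\Lambda_N$ for $w\in I_N$.

By Theorem \ref{thm:motives}, one has $[w]\in\Lambda_w$ for $w=11,15,17,19,21,25$, and $[5],[7],[13]\in\Lambda_{25}$. Thus $[10]=[5]^2-2\in\Lambda_{50}$, and
\[[1]=[11][10]-[21],\qquad[3]=[7][10]-[17],\qquad[9]=[1][10]-[11]\]
all lie in $\Lambda_{111}$. So $[w]\in\Lambda_{111}$ for every $w\in I_{21}$. Since $[22]=[11]^2-2\in\Lambda_{22}$, the identity $[w+22]=[w][22]-[w-22]$ gives $[w]\in\Lambda_{w+110}$ for every odd $w\ge1$. This settles the case $w\le139$.

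Every $w\ge141$ can be written as $11a+15b$ with $a\ge0$ and $0\le b\le10$. The motive
\begin{equation}\label{eq:Tw}
T_w=\Sym^aM_{11}\otimes\Sym^bM_{15}
\end{equation}
has weight $w$, and its Hodge vector has coordinate $1$ at $w$. We conclude by induction on $w$.
\end{Proof}

The next statement now follows by a standard argument on semigroups, compare \cite{Khovanskii}.

\begin{Proposition}\label{prop:saturation}
Let $z_k\in\Z^{I_N}$ and let $t_k\to\infty$ be real numbers. If $z_k/t_k$ converges to an interior point $x$ of $\cC_N$, then $z_k\in\Sigma_N$ for all large $k$.
\end{Proposition}
\begin{Proof}
Choose $g_1,\dots,g_m\in\Sigma_N$ such that $x$ is interior to the cone $\mathcal D$ that they span. Every integral vector of $\mathcal D$ is the sum of an element of $\Sigma_N$ and an integral vector $p=\sum a_jg_j$ with $0\le a_j<1$. There are finitely many such $p$, and by Lemma \ref{lem:lattice} each is a difference of elements of $\Sigma_N$. So there is $b\in\Sigma_N$ such that $b+p\in\Sigma_N$ for all of them. For large $k$ one has $z_k-b\in\mathcal D$, hence $z_k\in\Sigma_N$.
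\end{Proof}

\section{Estimates for Hodge numbers}

In this section $v=c(n,d)/3$. Let $S$ be the sum of $n$ independent random variables, each uniform on $\{(2k-d)/d:1\le k\le d-1\}$. Its law on $n+\frac2d\Z$ is symmetric and log-concave, hence unimodal. By \eqref{eq:griffiths}, $h_{n,d}(w)=(d-1)^n\Prob(S=w)$. We normalize this by setting
\begin{equation}\label{eq:fourier}
\widehat h_{n,d}(w)=\frac d2\sqrt{2\pi v}\,\Prob(S=w)=\sqrt{\frac v{2\pi}}\int_{-\pi d/2}^{\pi d/2}\phi(t)e^{-iwt}\,dt,
\end{equation}
where
\[\phi(t)=\left(\frac{\sin\alpha t}{\alpha t}\cdot\frac{\beta t}{\sin\beta t}\right)^n,\qquad\alpha=1-\frac1d,\quad\beta=\frac1d.\]
For $|z|<\pi$ one has $-\log(\sin z/z)=\sum_{k\ge1}a_kz^{2k}$, with $a_k>0$, $a_1=1/6$, $a_2=1/180$ and $\sum_{k\ge3}a_k<0.000382$. Moreover, $0\le n(\alpha^{2k}-\beta^{2k})\le n(\alpha^2-\beta^2)=3v$. It follows that $\phi(z)=\exp(-vz^2/2-R(z))$, where $R\ge0$ on $(-\pi,\pi)$ and
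\begin{equation}\label{eq:R}
|R(z)|\le\frac{v|z|^4}{56},\qquad\Bigl|R(z)-\frac{\kappa vz^4}{60}\Bigr|\le\frac{v|z|^6}{870}\qquad\text{for }|z|\le1.
\end{equation}
Here $\kappa=\alpha^2+\beta^2\in[5/9,1]$.

We need an explicit Edgeworth expansion with a small relative error. The method is classical, see \cite{Petrov}. A weighted comparison with the Gaussian law is proved in \cite{Ch}.

\begin{Lemma}\label{lem:edgeworth}
Assume $v\ge220$, and let $w$ be odd with $y=w^2/v\le32$. Put $H(y)=y^2-6y+3$. Then
\[\Bigl|\log\widehat h_{n,d}(w)+\frac y2+\frac{H(y)}{77v}\Bigr|\le(y^2+3)\Bigl(\frac1{150v}+10^{-7}\Bigr).\]
\end{Lemma}
\begin{Proof}
One has $0\le\phi(t)\le e^{-vt^2/2}$ for $|t|\le\pi$, and $|\phi(t)|\le(3\pi/4|t|)^n$ for $\pi\le|t|\le\pi d/2$. Since $n\ge3v\ge660$, the range $|t|\ge8/\sqrt v$ contributes less than $10^{-14}$ to \eqref{eq:fourier}.

We move the remaining segment to $z=(s-i\sqrt y)/\sqrt v$, $|s|\le8$. On the rectangle between the two segments one has $|z|^2\le96/v<1$, so $|R(z)|\le3/4$. On its vertical sides $|\phi(z)e^{-iwz}|\le e^{-32+3/4}$, and these sides contribute less than $2\cdot10^{-13}$. The new segment contributes
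\[e^{-y/2}\frac1{\sqrt{2\pi}}\int_{-8}^8e^{-s^2/2}e^{-R(z)}\,ds.\]
Put $q=s^2+y$. The inequality $|e^{-R}-1+R|\le\frac23|R|^2$, valid for $|R|\le3/4$, and \eqref{eq:R} give
\[\Bigl|e^{-R(z)}-1+\frac{\kappa(s-i\sqrt y)^4}{60v}\Bigr|\le\frac1{v^2}\Bigl(\frac{q^3}{870}+\frac{q^4}{4700}\Bigr).\]
For a standard Gaussian variable $s$, the mean of $(s-i\sqrt y)^4$ is $H(y)$. The means of $q^3$ and $q^4$ are
\[y^3+3y^2+9y+15\le36(y^2+3),\qquad y^4+4y^3+18y^2+60y+105\le1171(y^2+3).\]
Extending the integral of the main term to $\R$ costs less than $10^{-14}$. The absolute errors met so far add up to less than $10^{-12}$, and $10^{-12}e^{y/2}\le10^{-8}(y^2+3)$ for $y\le32$. Thus $u=e^{y/2}\widehat h_{n,d}(w)-1$ satisfies
\[\Bigl|u+\frac{\kappa H(y)}{60v}\Bigr|\le(y^2+3)\Bigl(\frac{0.3}{v^2}+10^{-8}\Bigr)\le(y^2+3)\Bigl(\frac{0.0014}{v}+10^{-8}\Bigr).\]
As $|H(y)|\le y^2+3$, we get $|u|\le(y^2+3)(0.0181/v+10^{-8})\le0.085$. Hence
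\[|\log(1+u)-u|\le0.6u^2\le(y^2+3)(0.001/v+10^{-9}).\]
Finally $|\kappa/60-1/77|\le0.0038$, and $0.0014+0.001+0.0038<1/150$.
\end{Proof}

\begin{Lemma}\label{lem:tail}
For $L\ge3$ one has $\sum_{w>L}\widehat h_{n,d}(w)\le\sqrt{\pi v/2}\;e^{-(L-2)^2/2v}$, the sum being over odd $w$.
\end{Lemma}
\begin{Proof}
By unimodality, $d\Prob(S=w)\le\Prob(w-2<S\le w)$ for $w\ge3$. So the sum is at most $\sqrt{\pi v/2}\,\Prob(S>L-2)$. By the product formula for the sine, the mean of $e^{bS}$ is
\[\prod_{k\ge1}\left(\frac{1+\alpha^2b^2/\pi^2k^2}{1+\beta^2b^2/\pi^2k^2}\right)^n\le e^{vb^2/2}.\]
We apply Markov's inequality with $b=(L-2)/v$.
\end{Proof}

\section{A threshold for sums of regular forms}

Let $2\le f\le\infty$. Following \cite{Ch}, we write $\Pi_{n,d,f}$ for the set of isobaric sums of regular forms of degree at most $f$, repetitions allowed, in which every odd $w\ge1$ occurs in exactly $h_{n,d}(w)$ of the weight sets. We will use two parts of \cite[Theorem B]{Ch}:
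\begin{equation}\label{eq:chenevier}
\Pi_{n,3,2}\ne\emptyset\iff n\ge4893,\qquad\text{and}\qquad\Pi_{2773,3,6}\ne\emptyset.
\end{equation}

\begin{Theorem}\label{thm:regular}
Let $n_0$ and $n$ be odd. Assume that $\Pi_{n_0,d_0,f}\ne\emptyset$ and $c(n_0,d_0)\ge660$. If $c(n,d)\ge c(n_0,d_0)+3$, then $\Pi_{n,d,f}\ne\emptyset$.
\end{Theorem}
\begin{Proof}
If $c(n_0,d_0)>1631$, then \eqref{eq:chenevier} allows us to replace $(n_0,d_0)$ with $(4893,3)$. So we may assume that $v_0=c(n_0,d_0)/3$ lies in $[220,544]$. We set $v=c(n,d)/3$ and $\sigma=1-v_0/v$, so that $1/(v_0+1)\le\sigma<1$. We write $h=A\widehat h$ and $h_0=A_0\widehat h_0$ for the Hodge vectors of $(n,d)$ and $(n_0,d_0)$. The constant $A=2(d-1)^n/(d\sqrt{2\pi v})$ exceeds $2^{600}$.

Call $w$ {\em central} if $y=w^2/v_0\le32$. There are at most $66$ central indices. With $\tau=1-\sigma$ one has
\[|H(y)-\tau H(\tau y)|\le\sigma(3y^2+12y+3)\le6\sigma(y^2+3).\]
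So for central $w$, Lemma \ref{lem:edgeworth} applied to both pairs yields
\begin{equation}\label{eq:ratio}
\Bigl|\log\frac{\widehat h(w)}{\widehat h_0(w)}-\frac{\sigma y}2\Bigr|\le(y^2+3)\Bigl(\frac{6\sigma}{77v_0}+\frac2{150v_0}+2\cdot10^{-7}\Bigr)\le\frac{\sigma(y^2+3)}{70}.
\end{equation}

Fix an element of $\Pi_{n_0,d_0,f}$, and let $k_W$ be the number of its constituents with weight set $W$. Put $A'=e^{-\sigma/20}A$ and $\lambda=A'/A_0$. For each $W$ consisting of central indices, we take $\lfloor\lambda k_W\rfloor$ copies of a form with weight set $W$. It remains to realize the integral vector
\[r=h-\sum_{W\text{ central}}\lfloor\lambda k_W\rfloor\sum_{w\in W}e_w.\]
If $w$ is not central, then $r(w)=h(w)\ge0$.

Each constituent that we have discarded has a noncentral index, and it contributes at most $1$ to any coordinate. By Lemma \ref{lem:tail} with $L=\sqrt{32v_0}$, there are at most $29.3e^{-15.2}A_0$ of them. So for central $w$ we get
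\begin{equation}\label{eq:loss}
0\le r(w)-\bigl(h(w)-\lambda h_0(w)\bigr)\le29.3e^{-15.2}A'+2^{66}\le0.005\,\sigma A'.
\end{equation}
We set
\[a_\pm(y)=\frac y2+\frac1{20}\pm\frac{y^2+3}{70}.\]
The function $a_-$ is concave, and it is positive at $0$ and $32$, hence on $[0,32]$. For $a\ge0$ one has $\sigma a\le e^{\sigma a}-1\le\sigma(e^a-1)$. Thus \eqref{eq:ratio} and \eqref{eq:loss} imply
\[\widehat h_0(w)\,a_-(y)\le\frac{r(w)}{\sigma A'}\le\widehat h_0(w)\bigl(e^{a_+(y)}-1\bigr)+0.005.\]
In particular, all coordinates of $r$ are nonnegative.

For $w\le37$, Lemma \ref{lem:edgeworth} shows that $e^{y/2}\widehat h_0(w)\in[0.998,1.002]$. The function $e^{-y/2}(e^{a_+(y)}-1)$ is increasing, so it is bounded above by its value at $w^2/220$. The function $e^{-y/2}a_-(y)$ is log-concave, so it is bounded below by the smaller of its values at $w^2/544$ and $w^2/220$. This gives the following bounds on $r/\sigma A'$.
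\begin{center}
{\small
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
index&$1$&$3$&$5$&$7$&$9$&$13$\\\hline
upper bound&$0.11$&$0.13$&$0.16$&$0.22$&$0.28$&$0.44$\\\hline\hline
index&$37$&$27$&$25$&$19$&$23$&$21$ and $29$\\\hline
lower bound&$0.113$&$0.28$&$0.31$&$0.23$&$0.29$&$0.26$ and $0.25$\\\hline
\end{tabular}}
\end{center}
Hence $r(1)\le r(37)$, $r(3)\le r(27)$, $r(5)\le r(25)$, $r(7)\le r(19)$, $r(9)\le r(23)$ and $r(13)\le r(21)+r(29)$. So the forms in \eqref{eq:table} remove the coordinates of $r$ in $\cE$ and leave a nonnegative integral vector. The latter is realized by forms of degree $1$.
\end{Proof}

\begin{Corollary}\label{cor:explicit}
Let $n$ be odd and $d\ge3$.
\begin{itemize}
\item[a)] The set $\Pi_{n,d,2}$ is empty if $660\le c(n,d)\le1627$, and nonempty if $c(n,d)\ge1634$.
\item[b)] The set $\Pi_{n,d,6}$ is nonempty if $c(n,d)\ge928$.
\end{itemize}
\end{Corollary}
\begin{Proof}
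We combine Theorem \ref{thm:regular} with \eqref{eq:chenevier}, noting that $c(4891,3)>1630$, $c(4893,3)=1631$ and $c(2773,3)<925$.
\end{Proof}

\section{Hypersurfaces of large degree}

The proof of Theorem \ref{thm:regular} discards constituents, which is not possible for an irreducible motive. For arbitrary motives we pass instead to the limit $d\to\infty$.

In this section $n\ge661$ is odd and $v=n/3$. Let $B_n$ be the density of the sum of $n$ independent variables uniform on $[-1,1]$, namely
\[B_n(x)=\frac1{2(n-1)!}\sum_{j=0}^n(-1)^j\binom nj\Bigl(\frac{n+x}2-j\Bigr)_+^{n-1}.\]
It is even, positive on $(-n,n)$, zero elsewhere, and nonincreasing for $x\ge0$. Its variance is $v$. We view a function as a vector by taking its values on $I_N$.

\begin{Lemma}\label{lem:limit}
For fixed $n$ and $w\in I_{n-2}$, as $d\to\infty$ one has
\[\frac{h_{n,d}(w)}{2(d-1)^{n-1}}=B_n(w)+\frac wdB_n'(w)+O(d^{-2}).\]
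\end{Lemma}
\begin{Proof}
Put $m=(n+w)/2$ and $X_j=md-j(d-1)$. Applying inclusion and exclusion to \eqref{eq:griffiths} gives
\[h_{n,d}(w)=\sum_{j<m}(-1)^j\binom nj\binom{X_j-1}{n-1}.\]
Now $\binom{X-1}{n-1}=(X-n/2)^{n-1}/(n-1)!+O(X^{n-3})$. Moreover, $X_j-n/2=(d-1)\bigl((n+x)/2-j\bigr)$ with $x=wd/(d-1)$. The terms with $j\ge m$ contribute $O(d^{1-n})$ to $B_n(x)$. So the left side of the statement is $B_n(x)+O(d^{-2})$, and we apply Taylor's formula.
\end{Proof}

The following two functions measure the effect of increasing $d$ and $n$ respectively:
\[r_1(x)=-xB_n'(x)+\frac2vB_n(x),\qquad r_2(x)=nB_{n+2}(x)-\Bigl(n-1-\frac2v\Bigr)B_n(x).\]

\begin{Proposition}\label{prop:direction}
The vector $r_1$ is interior to $\cC_{n-2}$, and the vector $r_2$ is interior to $\cC_n$.
\end{Proposition}
\begin{Proof}
Put $g(x)=(x^2+2)e^{-x^2/2v}$. We first claim that for $j=1,2$ and all real $x$,
\begin{equation}\label{eq:maxwell}
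\bigl|v\sqrt{2\pi v}\,r_j(x)-g(x)\bigr|\le1.
\end{equation}
Let $\phi(t)=(\sin t/t)^n$ and $G(t)=e^{-vt^2/2}$. The Fourier transforms of $r_1$, $r_2$ and $g/(v\sqrt{2\pi v})$ are
\[\phi\cdot\Bigl(1+\frac2v+n(t\cot t-1)\Bigr),\quad\phi\cdot\Bigl(1+\frac2v+n\Bigl(\frac{\sin^2t}{t^2}-1\Bigr)\Bigr),\quad G\cdot\Bigl(1+\frac2v-vt^2\Bigr).\]
For $|t|\le1$, both $t\cot t$ and $\sin^2t/t^2$ differ from $1-t^2/3$ by at most $2t^4/45$. Also $0\le G-\phi\le Gvt^4/56$, as in \eqref{eq:R}. So each of the first two transforms differs from the third by at most
\[G(t)\Bigl(\frac{2vt^4}{15}+\frac{vt^4}{56}(1.01+vt^2)\Bigr).\]
By Fourier inversion, this range contributes at most $2/5+(3.03+15)/56<0.73$ to the left side of \eqref{eq:maxwell}. For $|t|>1$ the first two transforms are at most $3n(0.85)^{n-3}t^{-2}$ in absolute value, and the third is at most $vt^2G(t)$. This range contributes less than $10^{-30}$, and the claim follows.

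Since $v>220$, one has
\[g(43)>27,\qquad g(w)>139\ \text{ for }w=19,23,25,27,\]
\[g(21)-g(13)=e^{-169/2v}\bigl(443e^{-136/v}-171\bigr)>45.\]
On the other hand, $g(1)\le3$, and $g(w)\le83$ for $w\in I_9$. So $r_1$ and $r_2$ satisfy the six inequalities of Lemma \ref{lem:interior} a). It remains to show that all their coordinates are positive. This is clear for $r_1$. By \eqref{eq:maxwell}, one also has $r_2(w)>0$ when $1\le w^2\le7v$, since then $g(w)>1$.

For larger $w$ we use a classical property of $B_n$, see \cite{CS}. The step function $B_n^{(n-1)}$ has $n-1$ sign changes. By Rolle's theorem, differentiating a continuous, piecewise polynomial, compactly supported function adds at least one sign change. Hence $B_n''$ has exactly two sign changes, say at $\pm x_0$, and $B_n$ is convex for $x\ge x_0$. Moreover,
\[0\le\int_\R x^2(x^2-x_0^2)B_n''(x)\,dx=12v-2x_0^2.\]
If $w^2>7v$, then $w-2>\sqrt{6v}\ge x_0$. As $B_{n+2}=B_n*B_2$, Jensen's inequality gives $B_{n+2}(w)\ge B_n(w)$. Thus $r_2(w)\ge B_{n+2}(w)>0$ for such $w\in I_n$.
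\end{Proof}

\begin{Theorem}\label{thm:degree}
Let $n\ge661$ be odd. The following statements are equivalent:
\begin{itemize}
\item[i)] $h_{n,d}\in\cC_{n-2}$ for infinitely many $d$;
\item[ii)] the vector $B_n$ is interior to $\cC_{n-2}$;
\item[iii)] $h_{n,d}\in\Sigma_{n-2}$ for all sufficiently large $d$.
\end{itemize}
Moreover, if they hold for $n$, then they hold for $n+2$.
\end{Theorem}
\begin{Proof}
Put $u_d=h_{n,d}/(2(d-1)^{n-1})$. By Lemma \ref{lem:limit},
\[d\Bigl(B_n-\Bigl(1-\frac2{vd}\Bigr)u_d\Bigr)\longrightarrow r_1\qquad\text{as }d\to\infty.\]
So by Proposition \ref{prop:direction}, the vector $B_n-(1-2/vd)u_d$ is interior to $\cC_{n-2}$ for all large $d$. If i) holds, then $u_d\in\cC_{n-2}$ for one such $d$. Hence $B_n$ is the sum of an element of the cone and an interior point, and ii) follows.

Since $u_d\to B_n$, Proposition \ref{prop:saturation} shows that ii) implies iii). Clearly iii) implies i).

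Finally, assume ii). As $B_n(n)=0$, the vector $B_n\in\R^{I_n}$ lies in $\cC_n$. Then $nB_{n+2}=r_2+(n-1-2/v)B_n$ is interior to $\cC_n$ by Proposition \ref{prop:direction}.
\end{Proof}

\section{The critical dimension}

Theorem \ref{thm:degree} leaves finitely many degrees undecided for each $n$. We check that there are none when $n$ is large.

\begin{Proposition}\label{prop:large}
There is an integer $n_1$ such that $h_{n,d}\in\Sigma_{n-2}$ for all odd $n\ge n_1$ and all $d\ge3$.
\end{Proposition}
\begin{Proof}
Let $n$ be large, and let $w_0$ be the largest index at which $h=h_{n,d}$ is nonzero. Replacing $k_j$ with $d-1-k_j$ in \eqref{eq:griffiths}, we see that $h(w)$ counts the elements of $\{0,\dots,d-2\}^n$ with sum $(n-w)d/2-n$. For odd $w<w_0$ this sum lies between $3$ and $n(d-2)/2$. So unimodality gives $h(w)\ge\binom n3$ for such $w$.

We run through the odd indices $w>249$ in decreasing order, starting from $w_0$. At the step $w$, we write the current coordinate at $w$ as $qm_w+k$ with $0\le k<m_w$, and we subtract the Hodge vector of $M_w^{\oplus q}\oplus T_w^{\oplus k}$, with $T_w$ as in \eqref{eq:Tw}. This removes the coordinate at $w$. The Hodge numbers of $T_w$ are at most $11$, so all the steps preceding $w$ lower the coordinate at $w$ by at most $11n^2<\binom n3$. Hence $q\ge0$ at every step.

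We are left with a vector $z_{n,d}\in\Z^{I_{249}}$ such that $h-z_{n,d}\in\Sigma_{n-2}$ and $|z_{n,d}(w)-h(w)|\le11n^2$ for $w\in I_{249}$. Since $c(n,d)\ge n/3$, Lemma \ref{lem:edgeworth} shows that all coordinates of $z_{n,d}/h(1)$ lie in $[0.9,1.1]$ for large $n$, uniformly in $d$.

If the statement failed, there would be a sequence of pairs with $n\to\infty$ and $z_{n,d}\notin\Sigma_{249}$. Along a subsequence, $z_{n,d}/h(1)$ would converge, and the limit would be interior to $\cC_{249}$ by Lemma \ref{lem:interior} b). This contradicts Proposition \ref{prop:saturation}.
\end{Proof}

We can now prove the main result.

\begin{Theorem}\label{thm:main}
There is an odd integer $n^*$, $661\le n^*\le1635$, with the following property. For all but finitely many pairs $(n,d)$ with $n\ge661$ odd and $d\ge3$, the following statements are equivalent:
\begin{itemize}
\item[a)] there is a good effective motive of weight $n-2$, with coefficients in $\overline\Q$, whose Hodge vector is $h_{n,d}$;
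\item[b)] there is such a motive $M$ with coefficients in $\Q$ and a nondegenerate alternating pairing $M\otimes M\to\Q(2-n)$;
\item[c)] $n\ge n^*$.
\end{itemize}
\end{Theorem}
\begin{Proof}
For $d\ge3270$ one has $c(1635,d)\ge1634$. So Corollary \ref{cor:explicit} a) and Theorem \ref{thm:motives} show that $h_{1635,d}\in\cC_{1633}$. We may therefore define $n^*\le1635$ as the least odd $n\ge661$ for which the statements of Theorem \ref{thm:degree} hold. They then hold for every odd $n\ge n^*$.

We recall from \S\ref{sec:prelim} that b) is equivalent to $h_{n,d}\in\Sigma_{n-2}$, that b) implies a), and that a) implies $h_{n,d}\in\cC_{n-2}$. For each of the finitely many odd $n$ with $661\le n<n^*$, statement a) thus holds for only finitely many $d$. For each odd $n\ge n^*$, statement b) fails for only finitely many $d$. By Proposition \ref{prop:large}, it never fails when $n\ge n_1$.
\end{Proof}

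\section{Final remarks and comments}

(i) Assume the analytic conjectures on $L$-functions of motives that are used in \cite{Ch}. Then the motive in (C) does not exist for odd $n\le661$, see \cite[\S1.4]{Ch}. In that case $n^*\ge663$, and Theorem \ref{thm:main} holds for all odd $n\ge3$. If every regular form of degree at most $6$ comes from a good effective motive, as expected, then Corollary \ref{cor:explicit} b) gives $n^*\le929$.

\medskip

(ii) The finite set of exceptions in Theorem \ref{thm:main} is not effective, since it depends on the unknown cones $\cC_{n-2}$. In particular, the theorem does not determine the constant ${\rm C}_{\rm hyp}$ of \cite[Question E]{Ch}, the infimum of $c(n,d)$ over the pairs with $n$ odd for which the motive in (C) exists.

\medskip

(iii) The parity of $n$ enters through Lemma \ref{lem:interior}. In odd weight every index outside $\cE$ is supplied on its own by an elliptic modular form. We know of no comparable supply of motives in even weight.

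\end{document}
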